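# Invertible Lagrangian concordances between unit conormal bundles of exotic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K_0,K_1\subset\mathbb R^4$ be closed surfaces whose exteriors are smoothly $s$-cobordant relative to the boundary. We prove that their unit conormal bundles are joined by an invertible Lagrangian concordance. There is no hypothesis on the fundamental group. Consequently, the connected surfaces in one topological isotopy class have at most two conormal cones up to Hamiltonian isotopy of the symplectization, and infinitely many smoothly distinct projective planes have the same one. No invariant which is functorial for Lagrangian concordances can distinguish these projective planes. The main tool is a Whitney trick for Lagrangian $4$-manifolds which touch themselves along a graph.

## 1. Introduction

**Convention.** Manifolds and maps are of class $C^\infty$ unless they are called topological. The $4$-manifolds at the ends of an $s$-cobordism are connected and oriented. Surfaces in $\mathbb R^4$ are closed, and may be disconnected or non-orientable.

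**Backgrounds.** A compact submanifold $K\subset\mathbb R^n$ has a conormal bundle $L_K\subset T^*\mathbb R^n$ and a Legendrian unit conormal bundle $\Lambda_K\subset UT^*\mathbb R^n$. The basic question is how much of the smooth topology of $K$ can be read from pseudo-holomorphic curve invariants of $\Lambda_K$ [EE].

For knots in $\mathbb R^3$, the conormal torus is a complete invariant [Sh, ENS], and its contact homology in degree $0$ is described by string topology [CELN]. Okamoto [Ok1] constructed a string topology algebra in every codimension and conjectured that it equals the Legendrian contact homology. Conormal bundles in high dimensions are distinguished in [As, Ok2].

In $\mathbb R^4$ the question has a special meaning, since there are surfaces which are topologically but not smoothly isotopic [FKV, Mi]. The definition of $\Lambda_K$ uses the smooth structure, so one may hope to detect such surfaces. A topological description of contact homology would settle this for one invariant. It would leave open the invariants which count curves of higher genus or with several positive punctures, and their stable homotopy refinements. We treat all of them at once by a geometric argument.

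Identify the symplectization of $UT^*\mathbb R^4$ with $T^*\mathbb R^4\setminus 0$. A *Lagrangian concordance* from $\Lambda_0$ to $\Lambda_1$ is an exact Lagrangian cylinder which agrees with the cones over $\Lambda_0$ and $\Lambda_1$ at the negative and positive ends. It is *invertible* if there is a concordance in the opposite direction such that both concatenations are carried to cones by compactly supported Hamiltonian isotopies. By Courte [Co, Proposition 2.7], an invertible concordance exists if and only if the two cones are Hamiltonian isotopic, with no condition on the support.

**Main results.** Take a large ball $B^4\subset\mathbb R^4$ and let $X_i=B^4\setminus\operatorname{int}\nu K_i$ be the exterior of $K_i$. We call $K_0$ and $K_1$ *$s$-equivalent* if there is a diffeomorphism $\theta\colon(\nu K_0,K_0)\to(\nu K_1,K_1)$ of tubular neighborhoods such that $X_0$ and $X_1$ are smoothly $s$-cobordant relative to the boundary. Here the boundaries are identified by $\theta$ and $\mathrm{id}_{S^3}$.

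**Theorem 1.1.** *If $K_0,K_1\subset\mathbb R^4$ are $s$-equivalent, there is an invertible Lagrangian concordance from $\Lambda_{K_0}$ to $\Lambda_{K_1}$. In particular, $L_{K_0}\setminus 0$ and $L_{K_1}\setminus 0$ are Hamiltonian isotopic in $T^*\mathbb R^4\setminus0$.*

*The concordance has the form $\varphi(L_{K_1})\setminus0$, where $\varphi$ is a compactly supported Hamiltonian diffeomorphism of $T^*\mathbb R^4$ and $\varphi(L_{K_1})$ meets the zero section cleanly along $K_0$.*

**Theorem 1.2.** *Let $K\subset\mathbb R^4$ have $c$ components. The unit conormal bundles of all smooth surfaces topologically isotopic to $K$ form at most $2^c$ classes up to invertible Lagrangian concordance. If $\pi_1(\mathbb R^4\setminus K)=\mathbb Z/2$, they form one class.*

*In particular, there are infinitely many smoothly non-isotopic projective planes in $\mathbb R^4$ whose unit conormal bundles are all invertibly concordant.*

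Suppose that an invariant of Legendrian submanifolds is functorial for concordances, with maps depending only on the compactly supported Hamiltonian isotopy class. Then it takes at most two values, up to isomorphism, on each topological isotopy class of connected surfaces. The last assertion of Theorem 1.1 also contrasts with the rigidity of clean intersections in $T^*\mathbb R^3$ found by Asano and Okamoto [AO].

We do not prove that $\Lambda_{K_0}$ and $\Lambda_{K_1}$ are Legendrian isotopic. Our Whitney disks use the symplectization direction in an essential way.

Both theorems follow from a statement about $4$-manifolds. Its terms are defined in Section 2.2.

**Theorem 1.3.** *Let $X_0,X_1$ be compact $4$-manifolds which are smoothly $s$-cobordant relative to the boundary. Then each admits an exact Lagrangian embedding into the cotangent bundle of the other, standard near the boundary, and these embeddings are mutually inverse up to isotopy. If $X_0,X_1$ are closed, then $T^*X_0$ and $T^*X_1$ are exact symplectomorphic.*

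The closest earlier result is that of Courte [Co]. He obtains invertible Lagrangian cobordisms from high-dimensional $h$-cobordisms between the Legendrian submanifolds themselves. In our situation it is the exteriors which are cobordant. Cotangent bundles of exotic $\mathbb R^4$'s were treated by Knapp [Kn]. The counterexample [OA] to the nearby Lagrangian conjecture is high-dimensional and diffeomorphic to its base, and we do not use it.

The proof of Theorem 1.3 has three parts.

1. We present $T^*X_0$ and $T^*X_1$ by attaching the same Weinstein cobordism along the two resolutions of one Legendrian immersion. Its double locus is a graph $\Theta$, which records the intersections of the handles of the $s$-cobordism.
2. Passing from one resolution to the other gives a Lagrangian immersion with double locus $\Theta$. A null-homotopic circle in the interior of a $4$-manifold bounds an embedded disk. Such disks, together with subcritical isotropic $3$-cells, allow us to embed a model in which $\Theta$ can be removed.
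3. Two consecutive passages cancel if their Whitney disks are parallel. A one-parameter argument shows that the disks can be separated, which gives invertibility.

Unlike the Whitney trick of Eliashberg and Murphy [EM], ours needs no loose Legendrian submanifold.

**Organization of paper.** Section 2 introduces the category in which the embeddings are inverse. Section 3 constructs the Legendrian model. Section 4 develops the Whitney trick and proves invertibility. Section 5 deduces the theorems.

## 2. Exact Lagrangian embeddings as morphisms

### 2.1 Notations and conventions

We give $J^1N$ the contact form $\alpha=p\,dy-dz$. Its symplectization is identified with $T^*(N\times\mathbb R_{>0})$ by
$$(t,y,p,z)\mapsto(y,t;\ tp\,dy+z\,dt).$$
Then $t\alpha=\lambda_{\rm can}-d(tz)$, and the cone over $j^1f$ is the graph of $d(tf)$.

For Weinstein structures we refer to [CE]. A Liouville homotopy induces a symplectomorphism of completions which preserves the Liouville forms up to the differential of a compactly supported function. We also use the following results.

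- **(N)** A Lagrangian embedding of $L$ extends to a symplectic embedding of a neighborhood of $L$ in $T^*L$. The extension can be prescribed near a closed subset, and is then unique up to isotopy. This also holds with parameters.
- **(H)** Legendrian immersions, and isotropic immersions of a $3$-cell, satisfy the $h$-principle in its relative, parametric and $C^0$-dense form [Gr, 3.4.2–3.4.3].
- **(F)** Consider two Weinstein domains of dimension at least $6$, each obtained from $T^*X$ by attaching subcritical handles away from $X$. Suppose that a diffeomorphism between them fixes $X$ and preserves the symplectic forms up to a homotopy of non-degenerate $2$-forms vanishing on $X$. Then the completions are symplectomorphic by a map which matches the completed copies of $X$ [EGL, Theorem 4.2(ii)].

### 2.2 The category

Fix a closed $3$-manifold $M$, possibly empty. For a compact $4$-manifold $X$ with $\partial X=M$, put $\hat X=X\cup(M\times[0,\infty))$.

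**Definition 2.1.** Let $(\mathcal V,\lambda)$ be an exact symplectic $8$-manifold containing $\hat X_1$ as a properly embedded submanifold on which $\lambda$ vanishes. A Lagrangian immersion $\ell\colon\hat X_0\to\mathcal V$ is *admissible* if it is the identity of $M\times[0,\infty)$ outside a compact set, and $\ell^*\lambda$ has a compactly supported primitive.

A *morphism* $X_0\to X_1$ is an isotopy class $[\ell]$ of admissible embeddings $\hat X_0\to T^*\hat X_1$.

Isotopies are constant outside a compact set, so they are induced by compactly supported Hamiltonian isotopies. To compose $[\ell_1]\circ[\ell_0]$, extend $\ell_1$ by (N), contract $\ell_0$ along the fibers into the domain of the extension, and compose the maps. By (N), this defines a category. The first assertion of Theorem 1.3 means that $X_0$ and $X_1$ are isomorphic in it.

A *thickening* of $X$ is the completion $\mathcal V$ of a Weinstein domain obtained from $T^*X$ by attaching subcritical handles away from $X$, such that the inclusion of $X$ in the domain is a simple homotopy equivalence.

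**Lemma 2.2.** *For every thickening there is a symplectomorphism $\mathcal V\to T^*\hat X$ which is the identity on $\hat X$.*

*Proof.* The additional handles form a cobordism on the complement of a neighborhood of $\partial X$ in $\partial T^*X$. This complement has fundamental group $\pi_1X$. The handles have index at most $3$, and the dual handles have index at least $5$. So the hypothesis makes the cobordism an $8$-dimensional $s$-cobordism, hence a product.

This gives the diffeomorphism required in (F). The condition on the forms holds because the domain retracts onto a neighborhood of $X$, where they agree. Finally, compose the symplectomorphism with the cotangent lift of a diffeomorphism of $\hat X$. ∎

Such a map changes the Liouville form by the differential of a function vanishing on $\hat X$. Therefore admissible embeddings into a thickening define morphisms.

**Lemma 2.3.** *Let $\mathcal V,\mathcal V'$ be thickenings of $X_1,X_2$. Let $\Omega\subset\mathcal V$ be an open set which contains $\hat X_1$ and the skeleton, and is invariant under the negative Liouville flow. Let $I\colon\Omega\to\mathcal V'$ be a symplectic embedding whose restriction $\ell_1$ to $\hat X_1$ is admissible. Then $\Omega\to\mathcal V$ is a homotopy equivalence, and*
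$$[I\circ\ell_0]=[\ell_1]\circ[\ell_0]$$
*for every admissible embedding $\ell_0\colon\hat X_0\to\Omega$.*

*Proof.* The negative flow moves every compact set into $\Omega$, which proves the first assertion. By Lemma 2.2, contraction along the fibers gives an isotopy in $\mathcal V$ from $\ell_0$ to an embedding $\ell_0'$ so close to $\hat X_1$ that $I\circ\ell'_0$ represents the composite. Apply the negative Liouville flow for a long time, reparametrizing the end of $\hat X_0$. This shows that $\ell_0$ and $\ell'_0$ are isotopic inside $\Omega$. ∎

## 3. A Legendrian model of an $s$-cobordism

Fix an $s$-cobordism $W$ from $X_0$ to $X_1$ relative to the boundary, and put $\pi=\pi_1W$.

### 3.1 The middle level

**Lemma 3.1.** *There is a $4$-manifold $X'$ containing two families $A=\bigsqcup A_i$ and $B=\bigsqcup B_i$ of oriented spheres with trivial normal bundles. They meet transversally, have connected union, and satisfy the following.*

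1. *$W$ is the union of the traces of the surgeries on $A$ and on $B$, which give $X_0$ and $X_1$ respectively. Moreover, $\pi_1(X'\setminus(A\cup B))=\pi_1X'=\pi$.*
2. *Apart from one point of each $A_i\cap B_i$, the points of $A\cap B$ are paired by framed immersed Whitney disks. Their boundaries are disjointly embedded, and their interiors miss $A\cup B$.*
3. *All intersection and self-intersection numbers of these disks vanish over $\mathbb Z\pi$.*

*Proof.* The first two assertions are the standard smooth part of the proof of the five-dimensional $s$-cobordism theorem; see [FQ, 7.1] or [BK, Chapter 20]. One takes handles of indices $2$ and $3$ whose intersection matrix over $\mathbb Z\pi$ is the identity. Finger moves make $A\cup B$ connected and give each sphere a framed immersed dual sphere meeting $A\cup B$ exactly once. Boundary twists and tubing into the duals give (2).

For (3), push each double point of the disks off a boundary arc lying on some $A_i$. This replaces it by two opposite intersections with $A_i$. Tube them into oppositely oriented parallel copies of the dual of $A_i$. The framings are unchanged, and all new double points cancel in pairs over $\mathbb Z\pi$. ∎

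Let $Z$ be the complement of an open regular neighborhood of $A\cup B$ in $X'$.

### 3.2 A three-dimensional block

We now give coordinates on the two surgeries of this neighborhood. They are called protocorks in [La].

For each sphere $v$ of $A\sqcup B$ having $n$ intersection points, take a $2n$-gon $D_v$. Its sides are alternately called *attaching* and *free*, and the attaching sides correspond to the intersection points. For every Whitney pair $(e^+,e^-)$, let the attaching side $e^-$ be the next one after $e^+$ in both polygons.

Choose $h\colon D_v\to[0,1]$ with the following properties.

- Its zero set is a star joining the center to the midpoints of the attaching sides. It has no other critical points, and $h^{-1}(1)$ is the union of the free sides.
- Near the center it is a positive multiple of $e^{-1/r^2}(1-\cos n\vartheta)$ in polar coordinates.
- Along each ray minus the center, and along its attaching side, there are coordinates $(\sigma,x')$ with $h=x'^2$ and $\sigma\ge0$. The side is $\{\sigma=0,\ |x'|\le1\}$, oriented by $x'$.

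To obtain such a function, take a large multiple of the displayed one and truncate $\{h\le1\}$.

Glue the blocks $D_v\times[-1,1]$, with last coordinate $x$, as follows. At a point of sign $\pm$ in $A_i\cap B_j$, set
$$(\sigma,x',x)_{A_i}=(-\sigma,\pm x,\pm x')_{B_j}.$$
The result is a $3$-manifold $N$ with corners. It is a regular neighborhood of the graph $\Theta=\{h=x=0\}$. Define smooth functions on $N$ by
$$(\rho_0,\rho_1)=\begin{cases}(1-x^2,\ 1-h)&\text{on the blocks of }A,\\(1-h,\ 1-x^2)&\text{on the blocks of }B,\end{cases}\qquad g=\rho_0-\rho_1 .$$
Since $\rho_0$ and $\rho_1$ depend on separate variables,
$$c_0\,d\rho_0+c_1\,d\rho_1\ \text{ vanishes exactly on }\Theta\quad\text{whenever }c_0c_1\ne0. \tag{3.1}$$

In $N\times\mathbb R^2_{u,w}$ put
$$\mathcal B=\{u^2\le\rho_0,\ w^2\le\rho_1\},\quad P_0=\mathcal B\cap\{u^2=\rho_0\},\quad P_1=\mathcal B\cap\{w^2=\rho_1\},\quad Y=P_0\cap P_1.$$
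Over a block of $A$, the set $\mathcal B$ is the product of the $3$-ball $\{h+w^2\le1\}$ and the disk $\{x^2+u^2\le1\}$. The blocks of $B$ are symmetric. Take the boundaries of these $3$-balls times the disks. The gluing rule exchanges base and fiber, and also reflects both at a negative point. It therefore defines the plumbing which is the regular neighborhood of $A\cup B$.

Thus $Y$ is the boundary of this neighborhood, $P_0$ and $P_1$ are its surgeries on $A$ and $B$, and $\mathcal B$ is the union of the handles of $W$. We have
$$X_i=P_i\cup_YZ,\qquad W\ \text{collapses to}\ \mathcal B\cup_YZ. \tag{3.2}$$

For a Whitney pair, the two free sides between $e^+$ and $e^-$, taken at $x=1$, form a component $c$ of the corner $\{\rho_0=\rho_1=0\}$. We call it a *Whitney corner*. In the plumbing, an annulus in $\{u=w=0\}$ joins $c$ to the Whitney circle on $A\cup B$. The constant section $\partial_w$ is tangent to $A$ and normal to $B$, so it is the Whitney framing.

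Choose the identification with the plumbing so that these annuli are collars of the disks of Lemma 3.1. This is possible because a trivialization of the normal bundle of a sphere can be prescribed along disjoint arcs. Then $c\subset Y$ bounds an immersed disk in $Z$ over which the framing $(\partial_u,\partial_w)$ extends.

### 3.3 Removing the critical set of $g$

Consider $\{|g|\le\frac14,\ \rho_0+\rho_1\ge1\}\subset N$. Its vertical boundary $\{\rho_0+\rho_1=1\}$ has one annulus for each corner circle. For every Whitney corner, attach to this annulus a *plate* $D^2\times[-\frac14,\frac14]$, and extend $g$ by the last coordinate. Call the result $N^+$.

Each Whitney pair now gives a disk in $g^{-1}(0)$ bounded by its two edges. Let $S$ be the union of $\Theta$ and these disks. Since each disk has a free edge, $S$ collapses to a graph.

**Lemma 3.2.** *There is a function $\tilde g$ on $N^+$ without critical points which equals $g$ near $\partial N^+$.*

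*Proof.* Let $\Sigma$ be the union of the annuli $\partial D_v\times[-1,1]$. As a cobordism from $\{\rho_0=0\}$ to $\{\rho_1=0\}$, the manifold $N$ is $\Sigma\times[-1,1]$ with $2$-handles attached along the circles $\partial D_v\times0$. Those of $A$ are attached on one side and those of $B$ on the other.

Each plate caps a boundary circle of $\Sigma$ and produces a bigon between two attaching circles. Isotopies across these disjoint bigons leave exactly one intersection for each pair $(A_i,B_i)$, and no others. All handles cancel, so $N^+$ is a product cobordism. ∎

**Lemma 3.3.** *There are compact sets $U_s\subset N^+$ decreasing to $S$, functions $g_s$ depending smoothly on $s\ge0$, and a constant $C_0\ge1$ with the following properties.*

1. *$g_s$ has no critical points and equals $g$ outside $U_s$.*
2. *$|g|+|g_s|=O(e^{-s})$ on $U_s$.*
3. *Every neighborhood of $\{c\,dg(y)\mid y\in S,\ |c|\le C_0\}$ in $T^*N^+$ contains $dg_s(U_s)$ for large $s$.*

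*Proof.* We construct a vector field $R$ with $Rg=g$. On $D_v$, patch the fields
$$\tfrac12r^3\partial_r,\qquad \tfrac12x'\partial_{x'}-\sigma\partial_\sigma,\qquad h\nabla h/|\nabla h|^2$$
by a partition of unity. Use them near the center, along the rays and attaching sides, and elsewhere, respectively. Each sends $h$ to $h$. Then add $\frac12x\partial_x$. On a plate, use $g\partial_g$ minus the radial field of $D^2$, patched to the previous field near the rim.

The field $R$ points outward along $\partial N^+$. Its zeros are the vertices of $\Theta$, the midpoints of the edges and the centers of the plates. Every orbit either leaves $N^+$ or converges to a zero, and connecting orbits respect the order just listed. The points which never leave form $S$.

Let $\varphi_s$ be the flow. Put $U_s=\varphi_{-s}(N^+)$ and $g_s=e^{-s}\tilde g\circ\varphi_s$ on $U_s$. Then (1) and (2) hold.

Write $d\tilde g=c\,dg+\eta$, where the function $c$ equals $\partial\tilde g/\partial g$ on the plates. Let $C_0\geq 1$ bound $|c|$. Then
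$$dg_s=(c\circ\varphi_s)\,dg+e^{-s}\varphi_s^*\eta .$$
An orbit spends a uniformly bounded time outside the inner parts of the plates and small neighborhoods of the zeros on $\Theta$. At those zeros the eigenvalues of $dR$ are at most $\frac12$. An orbit which enters the inner part of a plate stays there until it leaves $N^+$. There $\eta$ has only components along $D^2$, which the flow contracts. Hence $|\varphi_s^*\eta|=O(e^{3s/4})$, and (3) follows. ∎

### 3.4 Two Legendrian resolutions

Let $G$ be a compact connected Legendrian $3$-manifold with non-empty boundary, and let $\rho\ge0$ be a defining function of $\partial G$. Extend $G$ by a collar to $\hat G$. The *saucer* of $G$ is the Legendrian embedding of
$$\{(y,w)\in G\times\mathbb R\mid w^2=\rho(y)\}$$
whose front in a standard neighborhood $J^1\hat G$ is $z=\delta w^3$, for small $\delta>0$. This is the familiar Legendrian doubling. Its isotopy class depends only on that of $G$.

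Let $V(G)=T^*(\hat G\times\mathbb R)$ be the completed cotangent domain of $G\times[-1,1]$.

**Lemma 3.4.** *The contact boundary of $V(G)$ contains $J^1\hat G$ as an open subset, whose zero section is the positive conormal of $\hat G\times0$. The boundary of the zero section of $V(G)$ is Legendrian isotopic to the saucer of $G\subset J^1\hat G$.*

*Proof.* Choose a proper function $q\ge0$ and a vector field $v_G$ on $\hat G$ as follows. They vanish off a collar, $v_G$ points outward on the collar, $G=\{q\le1\}$, $v_Gq=\frac23q$, and $|\nabla v_G|\le\frac12$. For instance, start with $q=\exp(-e^{1/r})$ and $v_G=\frac23r^2e^{-1/r}\partial_r$ for a small collar coordinate $r>0$.

Put $v=v_G+\frac13w\partial_w$, and denote covectors by $\xi+\zeta\,dw$. The form
$$\lambda_{\rm can}-d\langle\xi+\zeta\,dw,v\rangle$$
represents the standard Liouville structure of $V(G)$. On the transverse hypersurface $\{\zeta=1\}$ it equals $\xi\,dy-dz$, where $z=\langle\xi,v_G\rangle-\frac23w$. This is the required $J^1\hat G$.

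The function $f=w^3/3+wq$ satisfies $vf=f$. So the graphs of $\tau\,df$, $0\le\tau\le1$, are conical and give a Legendrian isotopy. For $\tau=1$ we have $\zeta=w^2+q$. The final Legendrian is therefore $\{w^2=1-q\}\subset\{\zeta=1\}$, with
$$z=\tfrac23w(q-1)=-\tfrac23w^3.$$
After replacing $w$ by $-w$ and rescaling, it is the saucer. ∎

For $y\in N$ put $y^\pm=(y,\pm\sqrt{\rho_0},\mp\sqrt{\rho_1})\in Y$. This gives two copies $\Theta^\pm\subset Y$ of $\Theta$. The front used below is a fiberwise form of the Legendrian product of [LC].

**Proposition 3.5.** *There are a Liouville domain $(V,\lambda)$ with completion $V(N)$ and a Legendrian immersion $\phi\colon Y\to\partial V$ with the following properties.*

1. *A neighborhood of $\Theta$ in $J^1N$ embeds in $\partial V$, preserving contact forms. In this chart $\phi$ has exactly two sheets, $y^+\mapsto j^1g(y)$ and $y^-\mapsto j^10(y)$. There are no double points outside $\Theta$.*
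2. *Let $\beta$ be a cutoff function in the chart, equal to $1$ near $\Theta$, and let $\epsilon>0$ be small. Define $\phi_i$ by replacing $g$ with $g+(-1)^i\epsilon\beta$. After enlarging $V$ and rescaling $\lambda$, the embedding $\phi_i$ extends to a Lagrangian embedding $P_i\to V$ homotopic to the projection $P_i\to N\simeq V$. Moreover, for some Liouville form $\lambda_i=\lambda+df_i$, with $f_i$ supported in the interior, $V$ is obtained from $T^*P_i$ by attaching subcritical handles away from $P_i$.*

*Proof.* *Step 1.* For $0<\nu<1$, define $\psi_\nu\colon Y\to J^1\hat N$ by
$$z=(1-\nu)u^3+\nu w^3,\qquad p=\tfrac32\big((1-\nu)u\,d\rho_0+\nu w\,d\rho_1\big).$$
This is a Legendrian immersion. Changing the sign of only one non-zero coordinate among $u,w$ changes $z$. So a double point must come from $(y,u,w)$ and $(y,-u,-w)$ with $uw\ne0$ and $z=p=0$. By (3.1), this happens exactly when $y\in\Theta$, $u=-w$ and $\nu=\frac12$.

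Put $\phi=\psi_{1/2}$. The heights of its two middle sheets differ by $\rho_0^{3/2}-\rho_1^{3/2}=mg$, where $m>0$ is a function of $(\rho_0,\rho_1)$. Subtracting one sheet and dividing by $m$ gives the chart. Choose $\partial V$ so that the chart preserves contact forms. This proves (1).

Now take $\nu\le\frac12$ close to $\frac12$, and raise the sheet $y^+$ of $\psi_\nu$ by $\epsilon' m\beta$ with $\epsilon'\ge0$ small. By (3.1), the difference of the sheets still has critical set $\Theta$. Its value there is positive unless $(\nu,\epsilon')=(\frac12,0)$. Hence $\phi_0$ is isotopic to $\psi_\nu$ for $\nu<\frac12$. Similarly, $\phi_1$ is isotopic to $\psi_\nu$ for $\nu>\frac12$. By symmetry it suffices to treat $\phi_0$.

*Step 2.* Let $G=\{(y,u)\in N\times\mathbb R\mid u^2=\rho_0\}$, embedded in $J^1\hat N$ with front $z=u^3$. Then $P_0=\{w^2\le\rho_1\}\subset G\times\mathbb R$.

By scaling, $\phi_0$ is isotopic to the embedding with front $z=u^3+\delta w^3$. Write it as $(y_\delta,p_\delta,z_\delta)$ in a standard neighborhood of $G$ which preserves contact forms. The family $(y_\delta,p_\delta/\delta,z_\delta/\delta)$ extends smoothly to $\delta=0$, where its front is $w^3$. Therefore $\phi_0$ is isotopic to the saucer of $G$.

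*Step 3.* A tubular neighborhood of the hypersurface $G\subset\hat N\times\mathbb R$ is a copy of $P_0$. It has a $2$-dimensional spine, so its complement is connected and can be built with handles of index at most $3$. Hence $V(N)$ is Weinstein homotopic to $V(G)$ with subcritical handles attached.

By general position, these handles can be attached away from the Legendrian $G\subset\partial V(G)$ and from a thin saucer of it. By Lemma 3.4, this saucer has a filling with the properties in (2).

It remains to compare the two Legendrian embeddings $G\to\partial V$ of Steps 2 and 3. Both are homotopic to the projection to $N$. Both have Maslov class zero for the vertical polarization: one has a two-sheeted front with a Maslov potential, and the other is a conormal. Since $G$ retracts to a $2$-complex and $SU(3)$ is $2$-connected, their formal data are homotopic.

By (H) they are regularly homotopic. The isolated double points of a generic regular homotopy miss a spine of $G$. Shrinking $G$ to a neighborhood of the spine gives an isotopy. Extending all these isotopies to the completion proves (2). ∎

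## 4. A Whitney trick along a graph

### 4.1 Immersed Lagrangian manifolds

Put $V_t=V\cup(\partial V\times[1,t])$, and write
$$X_i=P_i\cup(Y\times[1,20])\cup Z.$$
Attach the Weinstein cobordism $T^*Z$ to $(V_{20},\lambda_i)$ along $\phi_i$, as in [EGL, Section 2]. Let $\mathcal V_i$ be the completion.

The subcritical handles in Proposition 3.5 miss $P_i$, so they can be attached last. The domain collapses to $V_{20}\cup_YZ$. Since $V_{20}\simeq N\simeq\mathcal B$ and free groups have trivial Whitehead group, (3.2) shows that $\mathcal V_i$ is a thickening of $X_i$.

Let $k\colon[1,20]\to\mathbb R$ equal $(-1)^j\epsilon t$ near $1$ and $(-1)^i\epsilon t$ near $20$. Define
$$\ell_k\colon\hat X_j\to\mathcal V_i$$
as follows. On $P_j$, and on $Z$ with its end, it is the inclusion. On $Y\times[1,20]$ it is the cone over $\phi$, with the sheet $d(tg)$ replaced by $d(tg+\beta k)$. This is an admissible immersion, and it is a homotopy equivalence by (3.2).

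All functions $k$ used below are $\epsilon$ times members of a fixed compact family. We take $\epsilon$ so small that the double locus of $\ell_k$ is exactly $\Theta\times\{k'=0\}$.

### 4.2 Whitney data and cancellation

Let $k'(a)=0$. In this subsection and the next, $\ell\colon\hat X\to\mathcal V_i$ is an admissible immersion which agrees with $\ell_k$ on the full preimage of a neighborhood of $\Theta\times\{a\}$. Its other double points, if any, are of the same kind.

Our model is $T^*(N^+\times\mathbb R_{>0})$ with two sheets: the zero section and the graph $\Gamma_k$ of $d(tg+k)$. It contains the compact isotropic $3$-complex
$$E_a=\{(y,a;\ ca\,dg(y))\mid y\in S,\ |c|\le C_0\}.$$
The parts $c=0$ and $c=1$ are copies of $S$ in the two sheets.

**Definition 4.1.** A *Whitney embedding at height $a$* is a germ of an embedding $\iota$ into $X$ of two copies of a neighborhood of $S\times\{a\}\subset N^+\times\mathbb R$. We require that it equals $(y,t)\mapsto(y^\pm,t)$ near $\Theta\times\{a\}$, and that its open disks meet no preimage of a double point of $\ell$.

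A *Whitney datum* inducing $\iota$ is a germ along $E_a$ of a symplectic embedding $\Psi$ of the model into $\mathcal V_i$. We require that it extends the given chart near $\Theta\times\{a\}$, that it restricts to $\ell\circ\iota$ on the two sheets, and that $\Psi^{-1}(\ell(\hat X))$ consists of these sheets only.

Suppose that $a$ is an isolated critical point of $k$. Choose a cutoff function $\chi(t)$ with small support, equal to $1$ near $a$. Then take $s$ large and put
$$F=tg+k(t)+\chi(t)\,t\,(g_s-g). \tag{4.1}$$
This function has no critical points with $t\in\operatorname{supp}\chi$:

- outside $U_s$ we have $d_yF=t\,dg\ne0$;
- where $\chi=1$ we have $d_yF=t\,dg_s\ne0$;
- at the remaining points we have $\partial_tF=k'+O(e^{-s})\ne0$.

By Lemma 3.3, the modified part of the graph lies in the domain of $\Psi$. Replacing $\Gamma_k$ by the graph of $dF$ gives an admissible immersion $\ell[\Psi]$. It has lost the double locus $\Theta\times\{a\}$ and has no new double points.

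Any two choices of $(\chi,s)$ are joined by increasing $s$ and interpolating $\chi$. The choices can also be made uniformly in a compact family, as long as no other critical point approaches $a$. Thus, if disjoint data cancel all double points, the isotopy class of the resulting embedding is well defined and is constant in such families.

**Lemma 4.2.** *Suppose that $k=(-1)^i\epsilon t$ near both ends, and that $k$ is monotone with only one critical point $a$. Then $\ell_k[\Psi]$ is isotopic to the inclusion $\hat X_i\subset\mathcal V_i$ for every Whitney datum $\Psi$.*

*Proof.* For $0<\sigma\le1$, the function $k^\sigma=(1-\sigma)k+\sigma(-1)^i\epsilon t$ has no critical points. So $\ell_{k^\sigma}$ is isotopic to the inclusion.

For small $\sigma$, the pullback of $\ell_{k^\sigma}$ by $\Psi$ and the model for $k^\sigma$ are small deformations of the same two sheets. They agree near $\Theta\times\{a\}$, and $H^1(S,\Theta)=0$. Hence they are related near $E_a$ by a small Hamiltonian isotopy. So $\Psi$ deforms, on a fixed neighborhood of $E_a$, to embeddings which identify $\ell_{k^\sigma}$ with its model.

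In (4.1), deform $k$ to such a $k^\sigma$. Then increase $s$ and deform $\chi$ to zero. During the last deformation $\partial_tF\ne0$ over $U_s$, so no double points appear. ∎

### 4.3 Existence and deformation of Whitney data

For a Whitney embedding $\iota$, the two copies of a disk of $S$ have the same boundary in $\mathcal V_i$. We call their union a *Whitney sphere*.

**Lemma 4.3.**

1. *If all Whitney spheres of $\iota$ are null-homotopic, then $\iota$ is induced by a Whitney datum.*
2. *Let $(\ell_\mu,a_\mu,\iota_\mu)_{0\le\mu\le1}$ be a family of immersions, heights and Whitney embeddings. Every datum inducing $\iota_0$ extends to a family of data $\Psi_\mu$ inducing $\iota_\mu$.*
3. *In (2), the data can be kept disjoint from another given family of data, provided that the initial data are disjoint and the Whitney embeddings are always disjoint.*
4. *In (2), let $O\subset\mathcal V_i$ be an open set containing both copies of $S$ given by $\ell_1\circ\iota_1$. If $(\mathcal V_i,O)$ is $3$-connected, we can arrange that $\Psi_1(E_{a_1})\subset O$.*

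*Proof.* Let $E^0\subset E_a$ be the union of the two copies of $S$ and the part over a small closed neighborhood of $\Theta$. By (N), the chart and $\iota$ extend to a symplectic embedding near $E^0$, also in families. The complex $E_a$ is obtained from $E^0$ by attaching three $3$-cells for each disk. The cell $0\le c\le1$ is attached along its whole boundary. The cells $c\le0$ and $c\ge1$ are attached along disks.

In (1), the hypothesis extends the map over the cells. Its differential extends as a symplectic bundle isomorphism because $\pi_2U(4)=0$. By (H), the cells can be made isotropic, with the prescribed framings of their symplectic normal bundles.

After a generic isotropic perturbation, the cells are disjointly embedded and meet $\ell(\hat X)$ only in $E^0$, because $3+4<8$. The isotropic neighborhood theorem now gives $\Psi$.

In (2), first extend the given homotopy near $E^0$ to a homotopy of maps of $E_a$. In case (4), we may assume that its final map has image in $O$.

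In $\mathcal V_i\times[0,1]$, the $4$-dimensional trace of the cells meets the $5$-dimensional trace of $\ell_\mu$ in finitely many points outside $E^0$. We push these points off the end $\mu=1$. Explicitly, after such an intersection occurs, we add to the cell a thin finger ending in a small $3$-sphere linking $\ell_\mu$, and let the sphere move with $\ell_\mu$. In case (4), the final sphere can be placed in $O$, since $O$ meets the connected manifold $\ell_1(\hat X)$. The final finger can also be placed in $O$, since $(\mathcal V_i,O)$ is $1$-connected.

The differential lifts along this homotopy. Apply the relative, parametric and $C^0$-dense form of (H). The cells become isotropic and still avoid $\ell_\mu$. Since $3+3+1<8$, a generic perturbation makes them embedded for all $\mu$ and gives the disjointness in (3). ∎

### 4.4 Choice of the Whitney embedding

The second assertion below is the reason for condition (3) of Lemma 3.1.

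**Lemma 4.4.** *There are embeddings $\iota_a$, $4\le a\le12$, with image in $(Y\times(a-1,20])\cup Z$. They form an isotopy which is vertical translation near $\Theta^\pm\times\{a\}$, and they satisfy the following.*

1. *If $a$ is the only critical point of $k$ in $[a-1,20]$, then $\iota_a$ is a Whitney embedding for $\ell_k$, and its Whitney spheres are null-homotopic.*
2. *Let $a\ge8$. In either $X_i$, there is an isotopy from $\iota_a$ to an embedding whose disks miss $\Theta^\pm\times[a-4,a)$. It is fixed near $\Theta^\pm\times\{a\}$ and avoids $\Theta^\pm\times\{a-4\}$.*

*Proof.* *Step 1.* For a Whitney corner $c$, consider the annulus in $g^{-1}(0)$ between $\Theta$ and $c$. Its two lifts $y\mapsto y^\pm$ approach $c\subset Y$ from the constant directions $\pm(1,-1)$ of the $(u,w)$-plane. Follow them in $Y\times\{a\}$ until just before $c$, and continue vertically to $t=20$. Then cap them by parallel copies of the immersed disk in $Z$.

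Near $c$, the normal direction of increasing $g$ is a constant direction in the $(u,w)$-plane. So it extends over these disks. We obtain an immersion of the two neighborhoods of $S\times\{a\}$ which is standard near $\Theta\times\{a\}$. Its disks miss $\{t<a\}$.

By Lemma 3.1(3), the double points of these disks cancel in pairs over $\mathbb Z\pi$. At each double point, push one sheet along an arc in the other disk and across an edge of its boundary. Use the same edge for both points of a cancelling pair. This gives the embedding $\iota_a$.

Each finger meets the strip below its edge exactly once. The two points coming from a cancelling pair have opposite signs and equal group elements. Make the construction for one $a$ with thin fingers, and move it vertically for the other values.

Each Whitney sphere is homotopic to one which runs over a disk in $Z$ twice, with opposite orientations. It is therefore homotopic into $V_{20}$, which has the homotopy type of a graph. This proves (1).

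*Step 2.* Let $X^\circ$ be the complement in $X_i$ of a thin neighborhood of $\Theta^\pm\times\{a\}$. Let $\Delta\subset X^\circ$ be the union of the disks. Choose a small $\kappa>0$ such that the disks miss $\Theta^\pm\times[a-\kappa,a)$, and take the removed neighborhood thinner than $\kappa$.

Let $H$ be a thin regular neighborhood of $\Theta^\pm\times\{a-\kappa\}$. Moving it vertically to height $a-4$ gives a path $\gamma$ in $\operatorname{Emb}(H,X^\circ)$ whose ends miss $\Delta$. We claim that $\gamma$ is homotopic, relative to its ends, to a path $\gamma'$ in $\operatorname{Emb}(H,X^\circ\setminus\Delta)$.

Since $S$ collapses to a graph, $\pi_1(X^\circ\setminus\Delta)=\pi_1X^\circ=\pi$. Hence $\pi_2(X^\circ,X^\circ\setminus\Delta)$ is the free $\mathbb Z\pi$-module on the normal disks of $\Delta$. Its coordinates are the intersection numbers with $\Delta$. By Step 1, the square swept out by each edge is zero in this module.

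So the claim holds for paths of continuous maps. By Smale–Hirsch theory it holds for paths of immersions of $H$. The resulting path in $X^\circ\setminus\Delta$ may be assumed to consist of embeddings, because a generic path of graphs in a $4$-manifold has no double points.

This path differs from $\gamma$ by a loop of embeddings which is null-homotopic through immersions. A generic null-homotopy has finitely many double points of the graph. The loop is therefore a product of loops which push a finger of an edge along a guiding arc and swing it around a small sphere linking an edge. This is the description due to Dax [Da]; see also [Gab]. The guiding arcs can be chosen disjoint from $\Delta$. Inserting these loops in our path proves the claim.

*Step 3.* Extend $\gamma$ to a vertical ambient isotopy of $X^\circ$ with end map $f$. Extend $\gamma'$ to an ambient isotopy fixed near $\Delta$, with end map $f'$. By the claim and isotopy extension, $f'$ and $f$ are isotopic through compactly supported diffeomorphisms which all agree on $H$.

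Therefore $\iota_a=f'\circ\iota_a$ is isotopic to $f\circ\iota_a$ in the complement of $\Theta^\pm\times\{a-4\}$. The disks of $f\circ\iota_a$ miss
$$f(\Theta^\pm\times[a-\kappa,a))=\Theta^\pm\times[a-4,a).$$
This proves (2). ∎

### 4.5 Invertibility

Let $\{i,j\}=\{0,1\}$ and $a\in\{4,8,12\}$. Choose $k$ equal to $(-1)^j\epsilon t$ for $t\le a-1$ and to $(-1)^i\epsilon t$ for $t\ge a+1$, with a single non-degenerate critical point at $a$. Denote the resulting immersion by
$$\ell^a_j\colon\hat X_j\to\mathcal V_i .$$
We call a Whitney datum for $\ell_j^a$ *normalized* if it induces $\iota_a$ and the image of $E_a$ misses $V_{a-2}$. Normalized data exist by Lemmas 4.3 and 4.4, since $V_{a-2}$ is a regular neighborhood of a graph.

**Proposition 4.5.** *Let $a\in\{8,12\}$. For every normalized datum $\Psi$ for $\ell_j^a$, there is a normalized datum $\Psi'$ for $\ell_i^{a-4}$ such that*
$$\big[\ell^a_j[\Psi]\big]\circ\big[\ell^{a-4}_i[\Psi']\big]=\mathrm{id}_{X_i}.$$

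*Proof.* *Step 1: bringing the two double loci together.* Let $k_1$ be the function which makes the transition of $\ell_i^{a-4}$ and then that of $\ell_j^a$. Deform it through functions $k_\mu$, $0\le\mu\le1$, fixed near both ends, whose critical points are exactly $a$ and $b_\mu=a-4\mu$. We can take
$$k_\mu'=(-1)^i(t-b_\mu)(t-a)\,m_\mu(t),\qquad m_\mu>0.$$
The function $k_0$ is monotone.

Since $\Psi$ is normalized, it is also a datum for $\ell_{k_1}$. Consider the following path. First keep $\ell_{k_1}$ fixed and move $\iota_a$ as in Lemma 4.4(2). Then keep the Whitney embedding fixed and decrease $\mu$ to $0$. By Lemma 4.3(2), $\Psi$ extends to data along this path. Denote those in the second stage by $\Psi_\mu$.

*Step 2: a parallel datum.* The maps $\Psi_\mu$ are defined on a common neighborhood of $E_a$. For small $\mu>0$ this neighborhood contains $E_{b_\mu}$. The germ of $\Psi_\mu$ there is a second datum $\Psi'_\mu$, disjoint from the first.

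The double cancellation is given by (4.1), with $\chi$ a sum of two cutoff functions. For large $s$, interpolate it to one cutoff function equal to $1$ near $[b_\mu,a]$. Then decrease $\mu$ to $0$. This is an isotopy to $\ell_{k_0}[\Psi_0]$, which represents the identity by Lemma 4.2.

*Step 3: separating the double loci.* Starting from this small positive $\mu$, run the path of Step 1 backward. By isotopy extension in $X_i$, the second Whitney embedding can be carried along, disjointly from the first and vertically near $\Theta^\pm\times\{b_\mu\}$. Carry the second datum along by Lemma 4.3(3).

We return to the original $\Psi$, together with a disjoint datum $\Psi''$ at height $a-4$, such that
$$\big[\ell_{k_1}[\Psi][\Psi'']\big]=\mathrm{id}_{X_i}. \tag{4.2}$$

Let $\iota''$ be the Whitney embedding of $\Psi''$. Both $\iota''$ and $\iota_{a-4}$ are joined to $\iota_a$ by isotopies which are vertical translations near $\Theta^\pm$. Hence they are isotopic in $X_i$ relative to a neighborhood of $\Theta^\pm\times\{a-4\}$. This isotopy may cross $\Theta^\pm\times\{a\}$, so we use it only after the double points there have been removed.

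*Step 4: recognizing the composite.* Perform the cancellation by $\Psi$ away from $V_{a-2}$ and from $\Psi''(E_{a-4})$. By (N), the identity of $V_{a-2}$ and the embedding $\ell_j^a[\Psi]$ extend to a symplectic embedding $I$ into $\mathcal V_i$ of a neighborhood of
$$V_{a-2}\cup\hat X_j\subset\mathcal V_j.$$
This set contains the skeleton and is invariant under the negative Liouville flow. Let $\Omega$ consist of the points whose negative orbits stay in the domain of $I$. It is open, because the skeleton is a compact attractor for this flow. So $\Omega$ satisfies the hypotheses of Lemma 2.3, and
$$I\circ\ell_i^{a-4}=\ell_{k_1}[\Psi].$$

The only double locus of this immersion is at height $a-4$. The isotopy from $\iota''$ to $\iota_{a-4}$ therefore consists of Whitney embeddings for it.

The map $I$ is a homotopy equivalence, since $\ell_j^a$ is one. Thus $(\mathcal V_i,O)$ is $3$-connected for $O=I(\Omega)\setminus V_{a-6}$. By Lemma 4.3(4), we can deform $\Psi''$ so that it induces $\iota_{a-4}$ and has image in $O$. Then $\Psi'=I^{-1}\circ\Psi''$ is a normalized datum for $\ell_i^{a-4}$. The assertion follows from (4.2) and Lemma 2.3. ∎

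## 5. Proofs of the main results

### 5.1 Four-manifolds

*Proof of Theorem 1.3.* Start with a normalized datum at height $12$ and apply Proposition 4.5 twice. We obtain morphisms $m_{12},m_4\colon X_1\to X_0$ and $m_8\colon X_0\to X_1$ with
$$m_{12}\circ m_8=\mathrm{id},\qquad m_8\circ m_4=\mathrm{id}.$$
Hence $m_8$ is an isomorphism.

Suppose that the manifolds are closed. By (N) and scaling, a morphism determines an isotopy class of exact symplectic embeddings of a disk cotangent bundle of any radius. Using $m_8$ and its inverse alternately, choose embeddings
$$D^*_{r_1}X_0\to D^*_{r_2}X_1\to D^*_{r_3}X_0\to\cdots.$$
Let $r_n\to\infty$ so quickly that each composite of two consecutive maps is isotopic to the inclusion inside its target. By Hamiltonian isotopy extension, the odd terms identify the direct limit with $T^*X_0$. The even terms identify it with $T^*X_1$. Both identifications are exact. ∎

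### 5.2 Unit conormal bundles

*Proof of Theorem 1.1.* Identify $\hat X_i$ with $\mathbb R^4\setminus K_i$, compatibly with $\theta$ near the surfaces and with the identity near infinity. A morphism $m\colon X_0\to X_1$ extends by $\theta$ to a morphism $\bar m\colon B^4\to B^4$. This extension, and its analogues for the other pairs $(X_i,X_j)$, respect composition.

*Step 1.* Let $m$ be an isomorphism given by Theorem 1.3. Inserting an automorphism $e$ of $B^4$ in a small ball of $X_0$ gives an automorphism of $X_0$ whose extension is $e$. Precompose $m$ with this automorphism for $e=\bar m^{-1}$. We may thus assume that $\bar m=\mathrm{id}$.

By isotopy extension, there is a compactly supported Hamiltonian diffeomorphism $\psi$ of $T^*\mathbb R^4$ whose restriction to the zero section is the extension of a representative of $m$. By (N), we may assume that $\psi$ is the cotangent lift of $\theta$ near $K_0$.

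The image of the zero section meets $L_{K_1}$ only in $K_1$. Hence $\psi^{-1}(L_{K_1})$ agrees with $L_{K_0}$ near the zero section and with $L_{K_1}$ at infinity. So
$$C_\psi=\psi^{-1}(L_{K_1})\setminus0\ \cong\ L_{K_1}\setminus K_1$$
is a Lagrangian concordance from $\Lambda_{K_0}$ to $\Lambda_{K_1}$. By admissibility, its primitive vanishes at both ends.

Construct $\psi'$ and $C_{\psi'}$ in the same way from $m^{-1}$. Let $\psi_\delta$ be the conjugate of $\psi$ by a strong contraction along the fibers, and put $\Phi=\psi'\circ\psi_\delta$. Then $\Phi^{-1}(L_{K_0})\setminus0$ is the concatenation of $C_\psi$ and $C_{\psi'}$. The restriction of $\Phi$ to $\hat X_0$ represents $m^{-1}\circ m=\mathrm{id}$.

*Step 2.* We may compose $\Phi$ on the left with Hamiltonian diffeomorphisms compactly supported in $T^*(\mathbb R^4\setminus K_0)$. This does not change $\Phi^{-1}(L_{K_0})$. Since $\Phi$ represents the identity morphism, we can first make it fix the zero section pointwise. It is already the identity near $K_0$, so by (N) we can then make it the identity near the whole zero section.

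Now $\Phi$ has compact support in $T^*\mathbb R^4\setminus0$. Let $T_r$ be the cotangent lift of translation in a fixed direction, generated by a linear Hamiltonian $H$. The path $\Phi_r=T_r\Phi T_{-r}$ is generated by $H-H\circ\Phi_r^{-1}$, which has compact support in $T^*\mathbb R^4\setminus0$. For large $r$, the support of $\Phi_r$ misses $L_{K_0}$.

Thus $\Phi_r^{-1}(L_{K_0})\setminus0$ is a compactly supported Hamiltonian isotopy from the concatenation to the cone over $\Lambda_{K_0}$. The other concatenation is treated in the same way, so $C_\psi$ is invertible. Take $\varphi=\psi^{-1}$. The Hamiltonian isotopy between the two cones follows from [Co, Proposition 2.7]. ∎

### 5.3 Exotic surfaces

*Proof of Theorem 1.2.* Let $X$ be the exterior of $K$, and let $K'$ be topologically isotopic to $K$. By uniqueness of normal bundles and the annulus theorem [FQ, 9.3 and 8.1], there is a homeomorphism $(B^4,K)\to(B^4,K')$ which is the identity near $S^3$ and a diffeomorphism between tubular neighborhoods. Let $f\colon X\to X'$ be its restriction to the exteriors.

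The Casson–Sullivan invariant
$$\mathrm{cs}(f)\in H^3(X,\partial X;\mathbb Z/2)\cong H_1(X;\mathbb Z/2)\cong(\mathbb Z/2)^c$$
is the only obstruction to extending the smooth structure from the boundary of the $5$-dimensional mapping cylinder of $f$ to its interior. It is additive under composition. See [KS, Essay IV] and [Gal, Section 2].

If two surfaces $K',K''$ give the same class, the induced homeomorphism $X'\to X''$ has vanishing invariant. Its mapping cylinder is then a smooth $s$-cobordism relative to the boundary. So $K'$ and $K''$ are $s$-equivalent, and Theorem 1.1 gives the bound $2^c$.

If $\pi_1X$ is finite cyclic, every class in $H^3(X,\partial X;\mathbb Z/2)$ is the invariant of a self-homeomorphism of $X$ relative to the boundary [Gal, Theorem 1.7]. For $\pi_1X=\mathbb Z/2$ we can therefore arrange that $\mathrm{cs}(f)=0$, and there is only one class.

Finally, Miyazawa [Mi] constructed infinitely many projective planes in $S^4$ which are topologically isotopic to a standard one and pairwise not smoothly isotopic. Their complements have fundamental group $\mathbb Z/2$. Regarded as surfaces in $\mathbb R^4$, they prove the last assertion. ∎
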